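\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\SO}{\mathit{SO}}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lk}{lk}
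\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Surgeries, splices and homology cobordism]{Surgeries on knots and splices do not generate the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integer homology cobordism group is not generated by Dehn surgeries on knots in the 3-sphere, even together with all splices of such knots. More generally, for every $n$, its quotient by integral surgeries on links with at most $n$ components has infinite rank. The obstruction is a torsion order in filtered mod 2 instanton homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $\Theta^3_\Z$ of oriented integer homology 3-spheres modulo smooth homology cobordism has infinite rank \cite{Furuta,FS90}. It is usually studied through families whose Floer homology is accessible: Seifert spaces, surgeries on knots in $S^3$, and splices of knots, such as the symmetric splices examined by Hendricks, Stoffregen and Zemke \cite{HSZ}. One would like to know how much of the group these families see. Seifert spaces do not generate it \cite{HHSZ}, and neither do graph manifolds \cite{MNT}. Whether surgeries on knots generate it is a well known question; see the surveys \cite{Hom,Savk}.

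In this paper we answer that question. Write $\Theta_n\subseteq\Theta^3_\Z$ for the subgroup generated by the homology spheres that are integral surgeries on links in $S^3$ with at most $n$ components. By the Lickorish--Wallace theorem, these subgroups exhaust $\Theta^3_\Z$.

\begin{thm}\label{thm:main}
For every $n$, the quotient $\Theta^3_\Z/\Theta_n$ contains a subgroup isomorphic to $\Z^\infty$.
\end{thm}

By a \emph{splice} we mean any homology sphere obtained by gluing two knot exteriors along their boundaries.

\begin{cor}\label{cor:main}
Dehn surgeries on knots in $S^3$ and splices of knots in $S^3$ together generate a subgroup of infinite corank in $\Theta^3_\Z$.
\end{cor}

The examples are surgeries on boundary links $L_p$, indexed by primes $p\ge 5$, which we build from trefoils and the incidence relation between points and lines in $\F_p^3$.

\begin{thm}\label{thm:examples}
Let $p>50(n+2)$ be prime. For all sufficiently large $k$, the homology sphere $S^3_{-1/k}(L_p)$ has infinite order in $\Theta^3_\Z/\Theta_n$.
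\end{thm}

\begin{rem}\leavevmode
\begin{enumerate}
\item In particular, every homology sphere in the class of $S^3_{-1/k}(L_p)$ has a prime summand that is not an integral surgery on a link with $n$ or fewer components.
\item We do not know whether the subgroup in Theorem~\ref{thm:main} can be taken to be a direct summand.
\end{enumerate}
\end{rem}

An \emph{elementary surgery} is a $\pm1$ surgery on a knot in a homology sphere. Let $\Sigma_k$ be the Brieskorn sphere $\Sigma(2,3,6k-1)$, which is $-1/k$ surgery on the left-handed trefoil. We normalize the energy of instantons so that the basic $\SU(2)$ instanton on $S^4$ has energy $1$. The geometric input is the following.

\begin{prop}\label{prop:geometry}
Let $p\ge5$ be prime, and put $b=p^3$, $m=p^2(p^2+p+1)$ and $Y=S^3_{-1/k}(L_p)$.
\begin{enumerate}
\item $Y$ is obtained from $S^3$ by a sequence of elementary $-1$ surgeries. It is also obtained from $\#^m\Sigma_k$ by $b$ elementary $+1$ surgeries.
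\item If $k$ is large, $Y$ has a metric for which every nonconstant instanton on $\R\times Y$ that converges to the trivial connection at $+\infty$ has energy greater than $p/(1000k)$.
\end{enumerate}
\end{prop}

Here is an outline of the argument. To a homology sphere and a small number $t>0$ we associate a complex over a valuation ring, in which a variable $T$ records energy. Its homology has rank one. We show that the order of its torsion changes by at most $3t$ under an elementary surgery, and does not grow under tensor products. So every class in $\Theta_n$ is represented by a complex with torsion order at most $3(n+2)t$, however many summands are needed to express it.

Now take $t$ comparable to $1/k$. As $m$ is much larger than $b$, Proposition~\ref{prop:geometry}(1) makes the class of the trivial connection on $Y$ divisible by a positive power of $T$, modulo torsion. Proposition~\ref{prop:geometry}(2) shows that this class is not divisible modulo $T^{p/(1000k)}$. Both can hold only if every complex representing $[Y]$ has torsion of order at least $p/(1000k)$.

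\subsection{Related work}

Auckly \cite{Auckly} found irreducible homology spheres that are not surgeries on knots, and Hom, Karakurt and Lidman \cite{HKL} found small Seifert examples. Nozaki, Sato and Taniguchi \cite{NST} found homology cobordism classes that contain no surgery on a knot. Fr{\o}yshov \cite{Froyshov} studied the action of the Stiefel--Whitney classes $w_2,w_3$ of the base point bundle on mod 2 instanton homology. Daemi and Miller Eismeier have announced that an invariant built from $w_3$ bounds $b^\pm$ of cobordisms, and so yields homology spheres of arbitrarily large surgery number. The idea that $w_3$ compensates for $b^+$ comes from these works, although we use none of their results. The obstructions just listed concern one manifold or one class, and do not exclude connected sums of many surgeries.

Our complex is a finite rank version of the framed instanton complex \cite{AB,Fukaya,ME}, filtered by the Chern--Simons functional as in \cite{Daemi,NST}. The one-parameter family of valuations is modeled on \cite{OSS,KM}. The use of torsion order is modeled on its use for unknotting numbers in knot Floer homology \cite{AE,DHST}. The transversality, compactness and gluing theorems that we quote are listed in Sections~\ref{sec:framed} and~\ref{sec:surgery}.

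\subsection*{Organization}
Section~\ref{sec:examples} constructs the examples and proves Proposition~\ref{prop:geometry}. Section~\ref{sec:floer} sets up the instanton complex and bounds its torsion order. Section~\ref{sec:proofs} contains the proofs of the main results.

\section{Surgeries, splices and the examples}\label{sec:examples}

\subsection{Surgery descriptions}

\begin{lem}\label{lem:kirby}\leavevmode
\begin{enumerate}
\item A homology sphere that is an integral surgery on an $n$-component link is obtained from $S^3$ by $n+2$ elementary surgeries.
\item Surgeries on knots in $S^3$ lie in $\Theta_2$, and splices of knots in $S^3$ lie in $\Theta_4$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), add split unknots with framings $+1$ and $-1$. The linking matrix becomes odd, indefinite and unimodular, so handle slides make it diagonal with entries $\pm1$.

For (2), $1/k$ surgery on a knot is an integral surgery on the knot and a meridian. For a splice, use the bases and conventions of \cite[Section 2]{HSZ}. The gluing matrix lies in $\mathit{SL}_2(\Z)$, and has upper right entry $\pm1$ because the splice is a homology sphere. After reversing one string orientation if necessary, it equals
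\[
\begin{pmatrix}a'&-1\\1-aa'&a\end{pmatrix}=HT_aHT_{a'}H,\qquad H=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad T_a=\begin{pmatrix}1&a\\0&1\end{pmatrix}.
\]
The procedure of \cite[Section 2.4]{HSZ} turns this factorization into an integral surgery on the two knots and a chain of two unknots joining them.
\end{proof}

\subsection{The links $L_p$}

The affine space $\F_p^3$ has $b=p^3$ points and $m=p^2(p^2+p+1)$ lines. For $p\geq5$ we have $m>6b$. Let $\Gamma=(c_{ij})$ be the $b\times m$ incidence matrix, and set $\mathsf A=I-\Gamma^T\Gamma$.

Let $w=(w_1,\dots,w_m)$ have entries in a Euclidean space. A line has $p$ points and two lines share at most one, so $|\Gamma w|^2\ge p|w|^2-(\sum|w_j|)^2$. Therefore
\begin{equation}\label{eq:code}
\langle \mathsf Aw,w\rangle\le |w|^2-\tfrac1p|\Gamma w|^2\le\tfrac1p\Big(\sum_j|w_j|\Big)^2 .
\end{equation}

Take the split union of $m$ left-handed trefoils, with genus one Seifert surfaces $F_j$ in disjoint balls. Choose a basis $e_j,e_j'$ of $H_1(F_j)$ with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. In the complement of the surfaces, choose a link $\gamma_1\cup\dots\cup\gamma_b$ with
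\[
\lk(\gamma_i,e_j)=0,\qquad \lk(\gamma_i,e_j')=c_{ij}.
\]
By changing crossings among the $\gamma_i$, we may assume that they form an unlink. Then $+1$ surgery on all the $\gamma_i$ gives $S^3$, and we define $L_p$ to be the image of the trefoils. It is a boundary link with Seifert matrix
\[
S=\begin{pmatrix}I&I\\0&\mathsf A\end{pmatrix}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:geometry}(1)]
A $-1/k$ surgery on a knot is the same as $-1$ surgery on $k$ parallel Seifert longitudes. All linking numbers among these curves vanish, which gives the first claim. The $\gamma_i$ have linking number zero with the trefoils and with each other, which gives the second.
\end{proof}

Let $E$ be the exterior of $L_p$, and let $\fg=\mathfrak{su}(2)$. The Seifert surfaces define a map from $\pi_1E$ onto the free group on the meridians, which kills the longitudes. Each $z\in\SU(2)^m$ therefore defines a representation $\rho_z$ of $\pi_1E$. Write $|z|^2=\sum_j\vartheta_j^2$, where $z_j$ has eigenvalues $e^{\pm i\vartheta_j}$ and $\vartheta_j\in[0,\pi]$. Put $R=\sqrt{p/5}$.

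\begin{lem}\label{lem:clean}
If $|z|\le R$, the space of cocycles $Z^1(\pi_1E;\Ad\rho_z)$ has dimension $3m$.
\end{lem}

\begin{proof}
Let $\mathsf T$ be the block diagonal map on $\fg^m$ with blocks $\Ad z_j$. Cut $E$ along the Seifert surfaces. The Mayer--Vietoris sequence shows that $E$ has the same twisted $H_0$ and $H_1$ as the free group, provided that
\[
\begin{pmatrix}\mathsf T&0\\0&\mathsf T\end{pmatrix}S-S^T=\begin{pmatrix}\mathsf T-1&\mathsf T\\-1&(\mathsf T-1)\mathsf A\end{pmatrix}
\]
is invertible. In that case the lemma follows.

Suppose $(v,w)$ lies in the kernel. Then $v=(\mathsf T-1)\mathsf Aw$ and $w=(\mathsf T-1)^*v$. Since $\|\Ad z_j-1\|\le2\vartheta_j$, Equation~\eqref{eq:code} and the Cauchy--Schwarz inequality give
\[
|v|^2=\langle\mathsf Aw,w\rangle\le\tfrac1p\Big(\sum_j 2\vartheta_j|v_j|\Big)^2\le\tfrac4p|z|^2|v|^2\le\tfrac45|v|^2 .
\]
So $v=0$, and then $w=0$.
\end{proof}

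\subsection{The energy gap}

We use the $\eps$-regularity theorem for instantons \cite[Section 2.3]{DK}. On a region of bounded geometry where an instanton has small energy $e$, its curvature and any fixed number of covariant derivatives are $O(e^{1/2})$ in the interior.

\begin{proof}[Proof of Proposition~\ref{prop:geometry}(2)]
Fix a flat metric $g_0$ on $\partial E$, and a metric on $E$ equal to $d\varrho^2+\varrho^2g_0$ on a collar $1\le\varrho\le2$. Let $N$ be the union of the surgery solid tori. Give it a metric of the same form on a collar $\frac12\le\varrho\le1$, and scale its lengths by a small factor $\varrho_0$. Join $N$ to $E$ by the cone $\varrho_0\le\varrho\le1$. We choose $\varrho_0$ last, depending on $k$. The constants $C$ and the $O$-terms below are independent of $k$ and $\varrho_0$.

Suppose that $A$ is a nonconstant instanton, in temporal gauge, with trivial limit at $+\infty$ and energy
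\[
\cE\le \frac{p}{1000k}=\frac{R^2}{200k}.
\]
Let $e(s)$ be its energy density at time $s$, and put $\eta(s)^2=\int_{s-1}^{s+1}e$. On $\{s\}\times E$ the curvature and its derivatives are $O(\eta(s))$. We will find a time at which the Chern--Simons functional of $A$ is too far from an integer.

\emph{Step 1: choosing the time.} Fix a finite presentation of $\pi_1E$ whose generators include the meridians. The holonomies of $A(s)$ along the generators form a point $h(s)$ in a product of copies of $\SU(2)$, which satisfies the relations up to an error $O(\eta(s))$. Let $z(s)$ be the meridian holonomies.

By Lemma~\ref{lem:clean}, the compact set $\{\rho_z:|z|\le R\}$ has an open neighborhood $U$ with two properties. Every representation in $\overline U$ is some $\rho_z$. Also, the distance from a point of $U$ to the manifold of all $\rho_z$ is at most $C$ times its error in the relations.

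On the compact set $\partial U\cap\{|z|\le R\}$ the error is bounded below, whereas $\eta^2\le\cE$. So for large $k$, as $s$ decreases from $+\infty$, the point $h(s)$ stays in $U$ until $|z(s)|$ reaches $R$. If that never happens, a flat limit of $A$ at $-\infty$ restricts to some $\rho_z$. It kills the longitudes and the surgery slopes, so it is trivial. Then $\cE$ is an integer, hence zero, which is a contradiction.

There is thus an interval $J$ on which $h(s)\in U$ and $|z(s)|$ runs through $[R/2,R]$ from one end to the other. The speed of $|z(s)|$ is $O(\eta(s))$, and $\int\eta^2=2\cE$. So $J$ has length at least $k/C$. By the Hardy--Littlewood maximal inequality, there is $s_0\in J$ such that
\begin{equation}\label{eq:maximal}
\int_{s_0-\varrho}^{s_0+\varrho}e\le C\varrho\,k^{-2}\qquad\text{for all }\varrho>0 .
\end{equation}
Put $A_0=A(s_0)$.

\emph{Step 2: estimates for $A_0$.} On $E$, the curvature of $A_0$ is $O(1/k)$ with its derivatives, and $h(s_0)$ is within $O(1/k)$ of some $\rho_z$. Comparing parallel transport on a finite cover by balls, we find a gauge in which $A_0$ is within $O(1/k)$, in $C^2$, of a flat connection $A_z$ with holonomy $\rho_z$. Use coordinates $(u,v)\in\R^2/\Z^2$ along the meridian and longitude of each boundary torus $T_j$. We may take $A_z|_{T_j}$ to be pulled back from the $u$-circle.

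On the cone, put $\varrho=e^{-\sigma}$. Energy is conformally invariant, so \eqref{eq:maximal} shows that the curvature of $A_0$ and its derivatives are $O(e^{-\sigma/2}/k)$ in the metric $d\sigma^2+g_0$. In radial gauge, $A_0$ therefore stays within $O(1/k)$ of $A_z|_{\partial E}$, in $C^2$, on every torus of the cone.

On $N$, with its unscaled metric, \eqref{eq:maximal} shows that the curvature tends to zero with $\varrho_0$, uniformly in $A$. So for small $\varrho_0$ there is a flat connection $B$ on $N$ as close to $A_0$ as we wish.

\emph{Step 3: a model connection.} The flat connection $B|_{T_j}$ is within $O(1/k)$ of $A_z|_{T_j}$. Let $\beta_j$ be the pullback to $T_j$ of its restriction to the circle $v=0$. Its holonomy around the $v$-circles is $1+O(1/k)$. The logarithm of this holonomy gives a $\beta_j$-parallel section $n_j=O(1/k)$, such that $B|_{T_j}$ is carried to $\beta_j+n_j\,dv$ by a gauge transformation within $O(1/k)$ of the identity in $C^1$.

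Define a connection $A'$ as follows. On $E$ it is a flat connection within $O(1/k)$ of $A_z$, with holonomy some $\rho_{z'}$, which restricts to the $\beta_j$. For $0\le\sigma\le1$ it is $\beta_j+\chi(\sigma)n_j\,dv$, where $\chi$ increases from $0$ to $1$. For $1\le\sigma\le2$ it is flat, and interpolates the small gauge transformation. Beyond that it is $B$.

Let $a=A_0-A'$. Then
\[
\CS(A_0)-\CS(A')=\pm\frac1{8\pi^2}\int\tr\Big((F_{A_0}+F_{A'})\wedge a-\tfrac13\,a\wedge a\wedge a\Big).
\]
On $E$ and the cone we have $a=O(1/k)$, and both curvatures have $L^1$ norm $O(1/k)$ in the metrics used above. For $\sigma\ge2$ the form $a$ has no $d\sigma$ component, so the cubic term vanishes there. The contribution of $N$ is negligible for small $\varrho_0$. Hence the difference is $O(k^{-2})$.

\emph{Step 4: the value of $\CS(A')$.} After a gauge transformation, $\beta_j=\alpha_j\xi_j\,du$ and $n_j=\ell_j\xi_j$, where $\xi_j$ is a unit imaginary quaternion and $\ell_j=O(1/k)$. Since $B$ extends over the solid torus, $\alpha_j-k\ell_j\in2\pi\Z$. A further gauge transformation arranges $\alpha_j=k\ell_j$.

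Multiply all $\alpha_j$ and $\ell_j$ by a parameter running from $1$ to $0$. This deforms $A'$ to a trivial connection, through connections that are flat outside $0\le\sigma\le1$. Integrating the first variation $\pm\frac1{4\pi^2}\int\tr(F\wedge\dot A)$, as in \cite{KK}, we obtain
\[
\CS(A')\equiv\pm\frac1{4\pi^2}\sum_j\alpha_j\ell_j=\pm\frac1{4\pi^2k}\sum_j\alpha_j^2\pmod\Z .
\]
Here $\alpha_j=O(1)$, and $\sum\alpha_j^2\ge|z'|^2\ge R^2/4-O(1/k)$. So the distance from $\CS(A_0)$ to $\Z$ is at least $R^2/(16\pi^2k)-O(k^{-2})$.

On the other hand, that distance is at most the energy of $A$ on $[s_0,\infty)\times Y$, which is at most $R^2/(200k)$. Since $16\pi^2<200$, this is a contradiction for large $k$.
\end{proof}

\section{Instanton invariants of homology cobordism}\label{sec:floer}

\subsection{$V$-complexes}

Let $\F$ be the field with two elements. Let $\Lambda$ be the ring of finite sums of powers $T^c$, with $c\ge0$ real and coefficients in $\F$. Let $V=\langle\iota_1,\iota_2\rangle\cong(\Z/2)^2$ be the diagonal subgroup of $\SO(3)$.

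\begin{define}
A \emph{$V$-complex} is a finitely generated free chain complex $(C,d)$ over $\Lambda$, graded by $\R$ with $\deg T=-8$, together with a homogeneous basis and an action of $V$ by graded chain maps. The action permutes the basis and fixes exactly one basis element $\theta$, which has degree $0$.

We say that $C$ is \emph{of Floer type} if $V$ acts freely on the other basis elements, and $d|_{T=0}$ has no entries to or from $\theta$.
\end{define}

Both classes are closed under tensor products, with the diagonal action. The ring $\Lambda$ is itself a $V$-complex. Another example is the cellular chain complex $Q$ of a box $\prod_{i=1}^3[-\delta_i,\delta_i]\subset\fg$, where $V$ acts by the adjoint action. A face of codimension $j$ has degree $-j$, and $\theta$ is the top cell.

\begin{define}
A \emph{local map} from $C$ to $C'$, of \emph{height} $b$ and \emph{error} $\eps$, is an equivariant, degree preserving chain map $Q^{\otimes b}\otimes C\to T^{-\eps}C'$ whose matrix entry from $\theta$ to $\theta$ is $1$.
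\end{define}

Compositions and tensor products of local maps are local, and heights and errors add. Indeed, the basis elements other than $\theta$ lie in orbits of even size, so they contribute nothing to the $\theta$-to-$\theta$ entry of a composition.

\subsection{Torsion order}

Let $\K$ be the fraction field of $\Lambda[x_1,x_2]$. For $0<t<1/8$, let $\nu=\nu_t$ be the valuation on $\K$ which gives $x_1^ix_2^jT^c$ the value $(i+j)t+c$, and gives a polynomial the least value of its monomials. Let $\cV$ be its valuation ring. For a $V$-complex $C$, define the ungraded complex
\[
\cK_t(C)=C\otimes_\Lambda\cV,\qquad D=d+x_1(1+\iota_1)+x_2(1+\iota_2).
\]
By Smith normal form, $\cK_t(C)$ is a direct sum of copies of $\cV$ and of two-step complexes $\cV\xrightarrow{T^e}\cV$. We call the numbers $e$ its \emph{exponents}. The \emph{torsion order} $\ord_t(C)$ is the largest exponent, or $0$ if there is none. It is the least $e$ such that $T^e$ kills the torsion in homology.

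The functor $\cK_t$ respects tensor products up to a twist. Define a ring map $\psi\colon\Lambda[x_1,x_2]\to\K[V]$ by $\psi(x_i)=x_i\iota_i$ and $\psi(T^c)=T^c$. For a nonzero polynomial $\lambda$, the element $\psi(\lambda)/\lambda$ lies in $\cV[V]$, and it squares to $1$. So $\psi$ extends to $\K$, and
\begin{equation}\label{eq:psi}
\psi(\lambda)\in\lambda\cdot\cV[V]^\times\qquad\text{for all }\lambda\in\K.
\end{equation}
Elements of $\cV[V]$ act on $\cK_t(C)$ by chain maps. For a basis element $q$ of a $V$-complex $B$, and $c\in\cK_t(C)$, set
\[
(\lambda q)\times c=q\otimes\psi(\lambda)c\ \in\ \cK_t(B\otimes C).
\]
The identity $1+\iota_i\otimes\iota_i=(1+\iota_i)\otimes\iota_i+1\otimes(1+\iota_i)$ shows that $\times$ satisfies the Leibniz rule. It identifies $\cK_t(B\otimes C)$ with the tensor product of $\cK_t(B)$ and $\cK_t(C)$ over $\cV$, where scalars pass to the second factor through $\psi$.

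\begin{lem}\label{lem:order}\leavevmode
\begin{enumerate}
\item $\ord_t(B\otimes C)\le\max\{\ord_t(B),\ord_t(C)\}$.
\item If $C$ is of Floer type, then $\cK_t(C)\otimes\K$ has one-dimensional homology.
\item If $C$ is of Floer type, then $\ord_t(C)$ is continuous in $t$, and tends to $0$ as $t\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Decompose $\cK_t(B)$. A summand $\cV$ contributes a copy of $\cK_t(C)$ to $\cK_t(B\otimes C)$. A summand with exponent $e$ contributes the cone of $\psi(T^e)=T^e$ on $\cK_t(C)$, and $T^e$ is null-homotopic on this cone. This proves (1).

The operator $x_1(1+\iota_1)+x_2(1+\iota_2)$ is exact on the group ring $\F(x_1,x_2)[V]$. Filtering by degree, we see that $D|_{T=0}$ has one-dimensional homology over $\F(x_1,x_2)$. The rank $\kappa$ of $D$ is at least that of $D|_{T=0}$, and $C$ has odd rank. So the two ranks agree, and (2) follows.

Let $\mu_j(t)\geq0$ be the least valuation of a $j\times j$ minor of $D$. These functions are continuous, and $\ord_t(C)=\mu_\kappa(t)-\mu_{\kappa-1}(t)$. Some $\kappa\times\kappa$ minor is nonzero at $T=0$, so $\mu_\kappa(t)\le\kappa t$. This proves (3).
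\end{proof}

The complex $Q$ is a tensor product of the complexes of three intervals, on which $V$ acts by its three nontrivial characters. For each interval, an endpoint plus a suitable linear form times the edge is a $D$-cycle. The three linear forms are $x_1$, $x_2$ and $x_1+x_2$. Let $\zeta\in\cK_t(Q)$ be the product of these cycles. The coefficient in $\zeta$ of a $j$-dimensional face is a form of degree $j$, and that of the top cell is
\[
w_3=x_1x_2(x_1+x_2),\qquad \nu(w_3)=3t .
\]
A local map $f$ of height $b$ and error $\eps$ induces a $\cV$-linear chain map
\[
\hat f\colon\cK_t(C)\to T^{-\eps}\cK_t(C'),\qquad \hat f(c)=f\big(\zeta\times(\cdots\times(\zeta\times c))\big).
\]
This assignment respects composition.

\begin{lem}\label{lem:loop}
If $f$ is a local map of height $b$ from $\Lambda$ to itself, then $\nu(\hat f(1))=3bt$.
\end{lem}

\begin{proof}
The top cell of $Q^{\otimes b}$ contributes $w_3^b$. Since $f$ preserves degree, it sends a face of codimension $j>0$ to $0$ or $T^{j/8}$. The contribution of such a face has valuation at least $(3b-j)t+j/8>3bt$.
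\end{proof}

\begin{lem}\label{lem:factor}
Let $K$ and $K'$ be finitely generated free complexes over $\cV$, and suppose that the exponents of $K'$ are at most $\tau$. Suppose that, modulo $T^{1/8}$, the map $T^c\cdot\id_K$ is homotopic to a chain map that factors through $K'$. Then every exponent $e$ of $K$ satisfies $\min\{e,\frac18-e\}\le c+\tau$.
\end{lem}

\begin{proof}
We may assume $e<1/8$. Multiplication by $T^\tau$ is null-homotopic on the two-step summands of $K'$. So, modulo $T^{1/8}$, the map $T^{c+\tau}\id_K$ is homotopic to a composition $gf$ through a free module with zero differential.

Let $u,v$ span a summand of $K$ with $Du=T^ev$. Then $T^ef(v)\equiv0$, so $f(v)$ is divisible by $T^{1/8-e}$. The coefficient of $v$ in any boundary is divisible by $T^e$. Apply the homotopy to $v$ and take the coefficient of $v$. We find that $T^{c+\tau}$ lies in the ideal $(T^e,T^{1/8-e})$.
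\end{proof}

\subsection{The framed instanton complex}\label{sec:framed}

We work with $\SO(3)$ bundles, which are trivial unless stated otherwise. A \emph{framed} connection is a connection with a frame of the bundle at a base point, up to gauge. The group $G=\SO(3)$ acts by changing the frame.

Let $Y$ be a homology sphere with a metric and a base point $y$. Choose a small holonomy perturbation of $\CS$, vanishing near the trivial connection $\theta$, for which critical points are nondegenerate and trajectories are regular. The framed critical set consists of a point $O_\theta$ and finitely many free orbits $O_\alpha\cong G$. Parallel transport along $\R\times\{y\}$ defines evaluation maps from the spaces of framed trajectories to the orbits at their two ends. These maps are equivariant, and hence are submersions.

We use connected cobordisms $W$ with $H_1(W;\Z)=0$ whose boundary components are homology spheres. They are of two kinds:
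\begin{enumerate}
\item[(a)] $b^+(W)=0$, and $W$ has at most three boundary components;
\item[(b)] $W$ is the trace of an elementary $+1$ surgery.
\end{enumerate}
Attach cylindrical ends, and join a base point of $W$ to each end by an arc. Parallel transport again defines evaluation maps. In case (a) we use the ASD equation. The trivial connection is a regular solution, and is isolated in the framed moduli space.

In case (b), choose a self-dual form $\omega$, supported in a small ball around the base point, that pairs nontrivially with the $L^2$ harmonic self-dual form. We add an unknown $\xi$ in a small ball in $\fg$, and use the equation
\begin{equation}\label{eq:thick}
F_A^+=\chi(A)\,\omega\otimes\xi .
\end{equation}
Here $\xi$ is spread over the ball in $W$ using the frame and radial parallel transport. The factor $\chi(A)$ is a decreasing cutoff function of the energy of $A$ near that ball. It equals $1$ for very small energy, and $0$ above the threshold for $\eps$-regularity. An Uhlenbeck limit of solutions is thus a solution, possibly with a smaller $\xi$. The group $G$ acts on the frame and on $\xi$ together. By the choice of $\omega$, the trivial solution $(\theta,0)$ is regular and isolated.

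The \emph{energy} $\cE$ of a solution is its Chern--Weil integral, corrected by the values of the perturbations at its limits. It is additive under gluing, and is positive on nonconstant trajectories. Modulo $\Z$, it is the drop in the perturbed functional. We use the following standard facts; see \cite[Chapters 3--5]{Donaldson} and \cite{Kronheimer}, and \cite{Fukaya,ME} for the framed versions.

\begin{enumerate}
\item[(A1)] Arbitrarily small holonomy perturbations, vanishing near the trivial solution, make all irreducible solutions regular, also in one-parameter families. Given $\eps>0$, if the perturbations and $\xi$ are small enough, then all solutions have $\cE\ge-\eps$.
\item[(A2)] A sequence of solutions of bounded energy has a subsequence that converges to a broken solution, away from bubbles. Each unit of bubbling carries energy $1$ and lowers the expected dimension by $8$.
\item[(A3)] Suppose that the pieces of a broken solution are regular; trivial pieces are allowed. Then the nearby framed solutions are parametrized by the neck lengths and the fiber product of the framed moduli spaces of the pieces over the intermediate orbits. The evaluation maps converge as the necks lengthen.
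\end{enumerate}

We turn these spaces into a finite complex by the method of cascades \cite[Appendix A]{Frauenfelder}. On each orbit choose a $V$-invariant Morse function and metric. Let $C(Y)$ be the free $\Lambda$-module on all the critical points.

An \emph{incoming chain} from a critical point $q$ starts at a point of the unstable manifold of $q$. It then performs the following move a finite number of times, possibly zero: follow a nonconstant framed trajectory, taken modulo translation, and then follow the downward Morse flow for a time $\ell\ge0$. \emph{Outgoing chains} to $q$ are defined by reversing time. Chains form manifolds with corners, because the evaluation maps are submersions.

A \emph{cascade} on $Y$ from $q$ to $q'$ is either a Morse trajectory, or an incoming chain from $q$ followed by a trajectory that ends on the stable manifold of $q'$. A \emph{cascade} on $W$ is a framed solution on $W$, called its \emph{main piece}, together with a matching incoming or outgoing chain on each end. In case (b) we also require $\xi$ to lie on a specified face of a small box. We count rigid cascades modulo $2$, weighted by $T^\cE$, where $\cE$ is the total energy.

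\begin{prop}\label{prop:maps}
For generic choices, cascades on $Y$ make $C(Y)$ a $V$-complex of Floer type, and $C(S^3)=\Lambda$. Cascades on $W$ define a local map from the tensor product of the complexes of the incoming ends to that of the outgoing ends. It has height $0$ in case (a) and height $1$ in case (b). Its error is as small as we wish, provided that the perturbations and the box are small.
\end{prop}

\begin{proof}
\emph{Gradings.} Choose a path of connections from $\alpha$ to $\theta$. Let $\cE_\alpha$ be its energy, and let $i_\alpha$ be the expected dimension of its framed moduli space minus $\dim O_\alpha$. The number $i_\alpha-8\cE_\alpha$ does not depend on the path. Add it to the Morse index to define the degree of a critical point on $O_\alpha$. By additivity of the index, cascades on $Y$ from $q$ to $q'$ have expected dimension
\[
\deg q-\deg q'+8\cE-1.
\]
On $W$ the same formula holds without the $-1$, where we sum the degrees over the ends and include the degree of the face. So our counts have the required degrees.

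\emph{Transversality.} A cascade on $Y$ of expected dimension at most $1$ has total instanton index at most $5$. Each trajectory has positive index, and returning to an orbit takes a multiple of $8$. So no orbit is visited twice. The only condition that needs to be made transverse is incidence with the last stable manifold. This holds for generic invariant Morse data, since $V$ acts freely on $O_\alpha$ for $\alpha\neq\theta$, and $O_\theta$ is a point.

On $W$, a trivial main piece imposes no matching conditions. For irreducible main pieces, modify the parallel transport to each end by a small generic gauge-equivariant function of the connection on a compact part of $W$, as in \cite[Section 7.3]{Donaldson}. Take the modification to be trivial near the reducible connections. It commutes with $G$ and is continuous under breaking. It makes the evaluation maps transverse to the countably many spaces of chains, on any subset of the ends. Generic side lengths of the box then make $\xi$ transverse to the faces.

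\emph{Compactness.} Consider cascades of dimension at most $1$. Each piece is subject to at most nine conditions: three for each orbit that it meets, and three for the box. So it lies in a framed moduli space of dimension at most $10$. If all of its limits are trivial, it is subject to at most three conditions, and the dimension is at most $4$.

A possibly broken solution with an irreducible limit has framed dimension at least $3$. Hence there is no room for a bubble in either case.

A nontrivial reducible solution is abelian with nonzero first Chern class, since $H_1(W)=0$. In case (b) there are none when $\xi$ and the perturbations are small, because $W$ is positive definite. In case (a) such a solution has trivial limits and expected framed dimension at least $8$. Joining it to an irreducible limit adds at least $4$. So these solutions do not occur either, even as pieces of limits.

\emph{The identities.} It follows that there are finitely many rigid cascades. In a one-dimensional space of cascades, (A3) pairs the ends where an instanton breaks with the boundary points where some $\ell$ equals $0$. At the remaining ends, either a Morse flow line breaks at a critical point, or $\xi$ reaches the boundary of its face. Counting them gives $d^2=0$ and the chain map identity.

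All choices are $V$-invariant, so the maps are equivariant. At $T=0$ the differential is the Morse differential, so $C(Y)$ is of Floer type. The trivial solution contributes $1$ to the $\theta$-to-$\theta$ entry of a cobordism map, and all other contributions come in free $V$-orbits. The bound on the error is (A1).
\end{proof}

Case (a) covers homology cobordisms, traces of elementary $-1$ surgeries, and the standard cobordisms in both directions between $Y\sqcup Y'$ and $Y\#Y'$. We will not need to know how $C(Y)$ depends on the choices. Each argument below involves finitely many manifolds. We first fix their metrics and a number $\eps>0$, and then choose the perturbations and boxes small enough for all of them. We call this a choice of \emph{small data}.

\subsection{Torsion order and surgery}\label{sec:surgery}

\begin{prop}\label{prop:surgery}
Let $Y'$ be obtained from $Y$ by an elementary surgery, and let $\eps>0$. For small data and every $t$, the map $T^{3t+\eps}\cdot\id$ on $\cK_t(C(Y))$ is homotopic, modulo $T^{1/8}$, to a chain map that factors through $\cK_t(C(Y'))^{\oplus2}$.
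\end{prop}

The idea is that $w_3$ is the Euler class of the base point bundle. The holonomy around the surgery curve gives a section of this bundle, which vanishes where the holonomy is $\pm1$.

\begin{proof}
Let $\gamma\subset Y$ be the surgery curve, and let $W$ be the trace. Let $Z=W\cup_{Y'}\overline W$ be its double. Then $Z$ is obtained from $I\times Y$ by surgery on the circle $\{\frac12\}\times\gamma$. So there are decompositions along $S^1\times S^2$,
\[
I\times Y=Z_0\cup(S^1\times D^3),\qquad Z=Z_0\cup(D^2\times S^2).
\]
Here $H_1(Z_0)=0$, and $H^2(Z_0)\to H^2(S^1\times S^2)$ is an isomorphism. Run the base arcs through $Z_0$, with the base point in the positive definite half of $Z$. Let $P^+$ be the trivial bundle on $Z$, and let $P^-$ be the bundle with $w_2$ dual to $\{0\}\times S^2$. Both are trivial on $Z_0$.

In this proof we count only cascades of energy less than $1/6$, so no bubbling occurs. All identities hold modulo terms whose energy exceeds $1/6$ minus an arbitrarily small error.

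We need the versions of (A2) and (A3) for a neck $S^1\times S^2$; see \cite{MMR,Taubes}. The framed flat $\SU(2)$ connections on $S^1\times S^2$ form a Morse--Bott critical manifold, which holonomy identifies with $\SU(2)$. Solutions on a cylindrical end converge exponentially to this manifold. Stretching the neck yields the fiber product over $\SU(2)$ of the framed moduli spaces of the two sides, whenever this is transverse.

In our energy range, solutions on the neck and on the two caps are flat. The flat connections on the caps are regular. The moduli space of $S^1\times D^3$ maps diffeomorphically onto $\SU(2)$, and that of $D^2\times S^2$ is a point.

Give $Z_0$ a third cylindrical end. Define $\Psi^\pm\colon Q\otimes C(Y)\to C(Y)$ by counting cascades whose main piece solves \eqref{eq:thick} on $Z_0$, and has limiting $\SU(2)$ holonomy $\pm1$ on that end. We compute $\Psi^++\Psi^-$ in two ways.

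\emph{First computation.} Consider \eqref{eq:thick} on $P^\pm$, for a path of metrics on $Z$ from one broken along $S^1\times S^2$ to one broken along $Y'$. At the first end the count is $\Psi^\pm$. Indeed, the two bundles differ by regluing with the nontrivial loop in $\SO(3)$, which changes the sign of the holonomy.

At the second end we continue the family in the usual way, by inserting Morse flow lines and further trajectories on $Y'$, until a flow line breaks. The count is then the composition of the maps defined by $P^\pm$ on $W$ and on $\overline W$. The factor $Q$ belongs to the positive definite half. Thus $\Psi^++\Psi^-$ is equivariantly homotopic to a sum of two compositions through $C(Y')$.

\emph{Second computation.} On $\R\times Y$, let $\hol(A)$ be the $\SU(2)$ holonomy around the core of $S^1\times D^3$, written in the frame at the base point. Its imaginary part lies in $\fg$. Impose \eqref{eq:thick} together with the condition $\operatorname{Im}\hol(A)=0$. When the neck is stretched, the count is $\Psi^++\Psi^-$.

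Deform the metric to the product metric. Then, for $0\le s\le1$, use the equations
\begin{equation}\label{eq:homotopy}
F_A^+=(1-s)\chi(A)\,\omega\otimes\xi,\qquad (1-s)\operatorname{Im}\hol(A)=\pm s\,\xi ,
\end{equation}
with a sign to be chosen below. At $s=1$ they say that $\xi=0$ and that $A$ is a trajectory. By translation invariance, only constant cascades are rigid. So $\Psi^++\Psi^-$ is equivariantly homotopic to the map $\Phi$ which sends $\theta\otimes c$ to $c$, and vanishes on the proper faces of the box.

\emph{Reducible solutions.} Irreducible solutions in these families are made transverse as in Proposition~\ref{prop:maps}. To justify the homotopies, it remains to show that the trivial solution is regular throughout, and that it is the only reducible solution.

Without the parameter $\xi$, each linearized problem at the trivial connection has no kernel and has cokernel $\fg$. On $Z$ this is because $b^+(Z)=1$. On $Z_0$ and $\R\times Y$ it is because of the holonomy condition. The cokernel is represented by a nonzero harmonic self-dual form, which on $\R\times Y$ is singular along the core circle. By unique continuation, this form does not vanish on the ball around the base point. So the trivial solution is regular exactly when $\omega$ avoids a certain hyperplane. We choose such an $\omega$ continuously along our paths of metrics, using the same form at their common endpoint $Z_0$.

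For \eqref{eq:homotopy}, let $\kappa\neq0$ be the linearized holonomy of the solution of $d^+a=\omega$. Regularity means that $(1-s)^2\kappa\mp s\ne0$, and one choice of sign achieves this for all $s$.

Finally, consider an unperturbed reducible solution with $\xi=0$. It is abelian, since $H^1(\,\cdot\,;\Z/2)$ vanishes on $W$, $Z$, $Z_0$ and $\R\times Y$. If its Chern class is $c$, its energy is $-c^2/4$. On $W$, $\overline W$, $Z$ and $\R\times Y$ the number $c^2$ is an integer, so energy less than $1/4$ forces the connection to be flat. On $Z_0$ the flat limit forces $c=0$. In all cases the solution is trivial. The families are compact and the trivial solution is isolated. So there are no other reducible solutions for small data either.

\emph{Conclusion.} Precompose the homotopies with $c\mapsto\zeta\times c$. We have $\Phi(\zeta\times c)=\psi(w_3)c$. By \eqref{eq:psi}, this map is $T^{3t}$ times a chain automorphism. Multiplying by $T^\eps$ clears the negative powers of $T$, and proves the proposition.
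\end{proof}

\begin{cor}\label{cor:order}
Suppose that $Y$ is obtained from $S^3$ by $n$ elementary surgeries, and that $n(3t+\eps)<1/16$. Then, for small data, $\ord_t(C(Y))\le n(3t+\eps)$.
\end{cor}

\begin{proof}
We prove the bound for all $t'\le t$ at once, by induction on $n$. The case $n=0$ is clear. The inverse of an elementary surgery is elementary. So Proposition~\ref{prop:surgery} and Lemma~\ref{lem:factor} show that $\ord_{t'}(C(Y))$ is either at most $n(3t'+\eps)<1/16$, or greater than $1/16$. By Lemma~\ref{lem:order}(3) it is continuous in $t'$, and small for small $t'$. Hence the first alternative always holds.
\end{proof}

\subsection{Brieskorn spheres}

Put
\[
r_k=\frac1{24(6k-1)}\le\frac1{120k}.
\]
We recall the following from \cite{FS85,FS90,Furuta}; see also \cite{HK}. The flat connections on $\Sigma_k$ are nondegenerate. The irreducible ones have Chern--Simons invariants of the form $\pm j^2r_k$ with $j$ odd, so these are nonzero multiples of $r_k$ modulo $\Z$. We use a perturbation that vanishes near the flat connections.

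Moreover, $\Sigma_k$ bounds a negative definite orbifold, the mapping cylinder of its Seifert fibration. This orbifold carries a one-dimensional moduli space of instantons with trivial limit and energy $r_k$. The moduli space has exactly one reducible point, and its energy is too small for bubbling.

The moduli space therefore has an odd number of broken ends. At each of them, a trajectory on $\R\times\Sigma_k$ into $\theta$ carries all of the energy. So for some flat connection $\alpha$, the number of index one trajectories from $\alpha$ to $\theta$ of energy $r_k$ is odd.

\begin{lem}\label{lem:brieskorn}
Let $t=2r_k$. Let $a\colon\Lambda\to C(\Sigma_k)$ be the local map of height $0$ given by $k$ elementary $-1$ surgeries, with error less than $r_k$. Then $a(1)$ is homologous over $\K$ to $T^{r_k}w$, for some cycle $w\in\cK_t(C(\Sigma_k))$.
\end{lem}

\begin{proof}
The exponents of $T$ are congruent modulo $\Z$ to differences of Chern--Simons invariants. Hence $a(1)\equiv\theta$ modulo $T^{r_k}$.

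Let $q$ be a Morse minimum on $O_\alpha$. A term of $dq$ with energy less than $2r_k$ has energy exactly $r_k$. It lies on an orbit with $\CS=0$, which must be $O_\theta$. Since $\nu(x_i)=2r_k$, it follows that $Dq\equiv T^{r_k}\theta$ modulo $T^{2r_k}$. We may take $w=T^{-2r_k}(T^{r_k}a(1)+Dq)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $Y=S^3_{-1/k}(L_p)$, with the metric of Proposition~\ref{prop:geometry}(2). Put
\[
t=2r_k,\qquad r=\frac p{1000k}.
\]
Take $k$ so large that $r<1/16$. Since $p>50(n+2)$, we have
\begin{equation}\label{eq:numbers}
3(n+2)t\le\frac{n+2}{20k}<r .
\end{equation}
Suppose that $\#^NY$ is homology cobordant to $Y_1\#\cdots\#Y_l$ for some $N\ge1$, where each $Y_i$ is an integral surgery on a link with at most $n$ components. Consider the following complexes of Floer type:
\[
B=C(\Sigma_k)^{\otimes Nm},\qquad C=C(Y)^{\otimes N},\qquad C'=C(Y_1)\otimes\cdots\otimes C(Y_l).
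\]
Propositions~\ref{prop:geometry}(1) and~\ref{prop:maps} provide local maps
\[
\begin{array}{ll}
a_0\colon\Lambda\to B,\quad a\colon\Lambda\to C,\quad f\colon C\to C',\quad g\colon C'\to C&\text{of height }0,\\[2pt]
h\colon B\to C&\text{of height }Nb,\\[2pt]
c\colon C\to\Lambda&\text{of some height }b'.
\end{array}
\]
Here $a_0$ and $a$ come from the $-1$ surgeries on $S^3$, and $c$ comes from undoing those that give $Y$. The maps $f$ and $g$ come from the homology cobordism and the connected sum cobordisms. The map $h$ comes from the connected sum cobordisms and the $+1$ surgeries on the $\gamma_i$.

Let $\eps>0$ be small. Choose the data so that these maps, and their compositions used below, have error at most $\eps$. We may also assume the following two properties.

First, by Lemma~\ref{lem:kirby}(1), Corollary~\ref{cor:order} and Lemma~\ref{lem:order}(1),
\begin{equation}\label{eq:short}
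\ord_t(C')\le\tau:=(n+2)(3t+\eps).
\end{equation}

Second, every nonconstant perturbed trajectory on $Y$ that ends at $\theta$ has energy at least $r$. If not, let the perturbations tend to zero, and translate each trajectory to the last time it enters a fixed small neighborhood of $\theta$. There is no bubbling, and $\theta$ is nondegenerate. So a subsequence converges to an instanton that contradicts Proposition~\ref{prop:geometry}(2). Writing $\pi\colon\cK_t(C)\to\cV$ for the coefficient of $\theta$, we conclude that
\begin{equation}\label{eq:gap}
\pi\big(D\,\cK_t(C)\big)\subseteq T^r\cV .
\end{equation}

By Lemma~\ref{lem:brieskorn} and the Leibniz rule, $\hat a_0(1)$ is homologous over $\K$ to $T^{Nmr_k}w_0$. Here $w_0\in\cK_t(B)$ is the product under $\times$ of $Nm$ copies of $w$. Define two cycles in $T^{-\eps}\cK_t(C')$ by
\[
u=\hat f\hat a(1),\qquad u'=\hat f\hat h(w_0).
\]
Lemma~\ref{lem:loop}, applied to $cgfa$ and to $cgfha_0$, gives
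\[
\nu(\hat c\hat g\,u)=3b't,\qquad\nu(\hat c\hat g\,u')=3(b'+Nb)t-Nmr_k .
\]
The homology of $\cK_t(C')\otimes\K$ is one-dimensional, by Lemma~\ref{lem:order}(2). So $[u]=\lambda[u']$ there, for some $\lambda$ with
\[
\nu(\lambda)=Nmr_k-3Nbt=N(m-6b)r_k>0 .
\]
Thus $T^\eps(u-\lambda u')$ is a cycle in $\cK_t(C')$ whose homology class is torsion. By \eqref{eq:short}, there is $v\in\cK_t(C')$ with
\[
T^{\tau+\eps}(u-\lambda u')=Dv .
\]

Apply $\pi\hat g$ to both sides. We have $\pi\hat g(u)=1$, because $gfa$ is a local map of height $0$. We also have $\nu(\lambda\,\pi\hat g(u'))\ge\nu(\lambda)-\eps>0$ for small $\eps$. So the left side has valuation exactly $\tau+\eps$. By \eqref{eq:gap}, the right side $\pi D\hat g(v)$ has valuation at least $r-\eps$. Therefore
\[
r\le(n+2)(3t+\eps)+2\eps .
\]
For small $\eps$ this contradicts \eqref{eq:numbers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
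Put $n_0=n$. Given $n_{j-1}$, use Theorem~\ref{thm:examples} to choose a homology sphere $X_j$ of infinite order modulo $\Theta_{n_{j-1}}$. Then choose $n_j\ge n_{j-1}$ with $[X_j]\in\Theta_{n_j}$.

Suppose that some nontrivial linear combination of the $[X_j]$ lies in $\Theta_n$. Let $j$ be the largest index with nonzero coefficient. Then a nonzero multiple of $[X_j]$ lies in $\Theta_{n_{j-1}}$, which is impossible. So the $[X_j]$ are linearly independent in $\Theta^3_\Z/\Theta_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:kirby}(2), the subgroup in question lies in $\Theta_4$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{HHSZ22}

\bibitem[AE20]{AE} A. Alishahi and E. Eftekhary, \emph{Knot Floer homology and the unknotting number}, Geom. Topol. \textbf{24} (2020).

\bibitem[Auc97]{Auckly} D. Auckly, \emph{Surgery numbers of 3-manifolds: a hyperbolic example}, Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

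\bibitem[AB96]{AB} D. Austin and P. Braam, \emph{Equivariant Floer theory and gluing Donaldson polynomials}, Topology \textbf{35} (1996).

\bibitem[Dae20]{Daemi} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. \textbf{169} (2020).

\bibitem[DHST21]{DHST} I. Dai, J. Hom, M. Stoffregen and L. Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. \textbf{25} (2021).

\bibitem[Don02]{Donaldson} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[DK90]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS85]{FS85} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985).

\bibitem[FS90]{FS90} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. \textbf{61} (1990).

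\bibitem[Fra04]{Frauenfelder} U. Frauenfelder, \emph{The Arnold--Givental conjecture and moment Floer homology}, Int. Math. Res. Not. (2004).

\bibitem[Fr{\o}23]{Froyshov} K. Fr{\o}yshov, \emph{Mod 2 instanton homology and 4-manifolds with boundary}, arXiv:2307.03950.

\bibitem[Fuk96]{Fukaya} K. Fukaya, \emph{Floer homology of connected sum of homology 3-spheres}, Topology \textbf{35} (1996).

\bibitem[Fur90]{Furuta} M. Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. \textbf{100} (1990).

\bibitem[HK11]{HK} M. Hedden and P. Kirk, \emph{Chern--Simons invariants, $SO(3)$ instantons, and $\Z/2$ homology cobordism}, Chern--Simons gauge theory: 20 years after, Amer. Math. Soc., 2011.

\bibitem[HHSZ22]{HHSZ} K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, \emph{On the quotient of the homology cobordism group by Seifert spaces}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022).

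\bibitem[HSZ24]{HSZ} K. Hendricks, M. Stoffregen and I. Zemke, \emph{A note on the involutive invariants of splices}, arXiv:2406.02957.

\bibitem[Hom22]{Hom} J. Hom, \emph{Homology cobordism, knot concordance, and Heegaard Floer homology}, Proceedings of the International Congress of Mathematicians 2022.

\bibitem[HKL16]{HKL} J. Hom, \c{C}. Karakurt and T. Lidman, \emph{Surgery obstructions and Heegaard Floer homology}, Geom. Topol. \textbf{20} (2016).

\bibitem[KK90]{KK} P. Kirk and E. Klassen, \emph{Chern--Simons invariants of 3-manifolds and representation spaces of knot groups}, Math. Ann. \textbf{287} (1990).

\bibitem[Kro05]{Kronheimer} P. B. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. \textbf{70} (2005).

\bibitem[KM21]{KM} P. B. Kronheimer and T. S. Mrowka, \emph{Instantons and some concordance invariants of knots}, J. London Math. Soc. \textbf{104} (2021).

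\bibitem[MNT26]{MNT} B. Mares, Y. Nozaki and M. Taniguchi, \emph{The homology cobordism group is not generated by graph homology 3-spheres}, arXiv:2609.15415.

\bibitem[ME19]{ME} M. Miller Eismeier, \emph{Equivariant instanton homology}, arXiv:1907.01091.

\bibitem[MMR94]{MMR} J. Morgan, T. Mrowka and D. Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.

\bibitem[NST24]{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[OSS17]{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017).

\bibitem[\c{S}av24]{Savk} O. \c{S}avk, \emph{A survey of the homology cobordism group}, Bull. Amer. Math. Soc. \textbf{61} (2024).

\bibitem[Tau93]{Taubes} C. H. Taubes, \emph{$L^2$ moduli spaces on 4-manifolds with cylindrical ends}, International Press, 1993.

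\end{thebibliography}

\end{document}
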